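\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\vre}{\varepsilon}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
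\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Id}{Id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Optimal density of lattice orbits]{Optimal density of lattice orbits on affine homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice in a simple matrix group $G$, and let $H$ be a reductive subgroup whose norm balls have volume $T^{a+o(1)}$, with $a>0$. By the pigeonhole principle, the points $x\gamma$ with $\|\gamma\|<T$ cannot fill the $d$-dimensional variety $V=H\backslash G$ at a scale finer than $T^{-a/d}$. We prove that this scale is always attained: for almost every $x,y\in V$, the distance from $y$ to these points is $T^{-a/d+o(1)}$. Ghosh, Gorodnik and Nevo proved this when the representation of $H$ on $L^2_0(G/\Gamma)$ is tempered. We assume nothing about the lattice or its spectrum. For semisimple $H$ we also show that the counting asymptotics of Gorodnik and Weiss hold, in measure, for balls of radius $T^{-\sigma}$ whenever $0<\sigma<a/d$. The proof combines entropy inequalities with a semistability property of the adjoint representation.
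\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a semisimple group of matrices, $\Gamma$ a lattice in $G$, and $V=H\backslash G$ a homogeneous space of dimension $d$ on which $\Gamma$ has dense orbits. Fix a matrix norm, and for $L\subset G$ put $L_T=\{g\in L:\|g\|<T\}$. For $x\in V$ and $A\subset V$ we compare
\[
N_T(A,x)=\#\{\gamma\in\Gamma_T: x\gamma\in A\},\qquad
\til N_T(A,x)=m\{g\in G_T: xg\in A\},
\]
where $m$ is the Haar measure giving $\Gamma$ covolume one. For a large class of semisimple $H$, Gorodnik and Weiss \cite{GW} proved that $N_T\sim\til N_T$ when $A$ is a fixed ball and $x\Gamma$ is dense. Both quantities are $T^{a+o(1)}$, where $a$ is the volume growth exponent of $H_T$.

This paper concerns balls that shrink as $T$ grows. A set of $T^a$ points cannot fill a $d$-dimensional region at a scale finer than $T^{-a/d}$. The question is whether a typical orbit fills it at every coarser scale.

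\subsection{A simple case}
Let $V$ be the variety of real quadratic forms of signature $(p,q)$ and determinant $(-1)^q$, where $1\le p\le q$ and $n=p+q\ge3$. The group $\Gamma=\SL(n,\Z)$ acts by change of variables. We are asking how closely a form $Q'$ can be approximated by $Q\circ\gamma$ with $\|\gamma\|<T$. Here $a=p(q-1)$ and $d=(n-1)(n+2)/2$.

For ternary forms, Ghosh, Gorodnik and Nevo \cite{GGN1} showed that the typical answer is $T^{-1/5+o(1)}$, which is the pigeonhole value. Their proof uses the fact that the representation of $\SO(1,2)$ on $L^2_0(G/\Gamma)$ is tempered. We show that the pigeonhole value is correct in every dimension and signature (Corollary \ref{cor:forms}).

\subsection{The general problem}
Fix a Riemannian metric on $V$. The two natural goals are:
\begin{itemize}
\item to show that $\dist(x\Gamma_T,y)=T^{-a/d+o(1)}$ for typical $x$ and $y$;
\item to show that $N_T\sim \til N_T$ for typical balls of any larger polynomial radius.
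\end{itemize}

Polynomial rates for almost every orbit were obtained by Gorodnik and Nevo \cite{GN}. The first goal is the subject of \cite{GGN1,GGN2}; see also \cite{GK}. Those papers bound the exponent between $2\theta a/d$ and $a/d$, where $\theta\le 1/2$ is the rate in the mean ergodic theorem for $H$ acting on $G/\Gamma$. For semisimple $H$ the bounds meet when $L^2_0(G/\Gamma)$ is a tempered representation of $H$. This often holds when $H$ is small compared with $G$, but it is false in general. For example, the exponent for the variety of $n\times n$ matrices of fixed determinant, $n>3$, is stated as an open problem in \cite{GGN1}. In the related $S$-arithmetic problem, temperedness has been replaced by automorphic density estimates for certain groups \cite{JK,FGN}. For the linear action on the plane, whose stabilizer is unipotent, see \cite{LN,Ke}.

We show that for reductive stabilizers in a simple group no spectral condition is needed.

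\begin{thm}\label{thm:intro}
Let $G$ be a connected simple Lie group of matrices, $\Gamma$ any lattice in $G$, and $H$ a proper reductive algebraic subgroup with growth exponent $a>0$. Then for almost every $(x,y)\in V\times V$,
\[
\min_{\gamma\in\Gamma_T}\dist(x\gamma,y)=T^{-a/d+o(1)}\qquad(T\to\infty).
\]
\end{thm}

In the notation of \cite{GGN1}, this says $\kappa_\Gamma=d/a$. Theorem \ref{thm:exponent} below also allows semisimple $G$. Theorem \ref{thm:count} achieves the second goal, in the sense of convergence in measure.

The results concern almost every pair of points, whereas in the tempered case \cite{GGN1} approximates every target. We obtain no rate for the $o(1)$, and we do not treat non-reductive stabilizers.

By duality, we must show that a $\delta$-neighborhood of a large ball in an $H$-orbit on $G/\Gamma$ does not overlap itself much before it fills the space. We measure the overlap by the mutual information between a random starting point and a random point of this neighborhood. The main step deforms the neighborhood: the ball in $H$ shrinks, the transversal directions thicken, and the volume stays constant. Up to a small error, the information does not decrease during the deformation. At the end it is small for trivial reasons, so it was small at the start.

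The monotonicity has three sources. The information is supermodular in the shape of the neighborhood (\S\ref{sec:basics}). A supermodular function invariant under a family of shears almost increases in every semistable direction (\S\ref{sec:convex}). Finally, a semistable direction with the required effect always exists (\S\S\ref{sec:modules}--\ref{sec:semistable}). A spectral gap is used only afterwards, and its size plays no role.

Several ingredients are borrowed. The entropy inequality goes back to Kaimanovich and Vershik \cite{KV}; see also \cite{Mad}. Inequalities of this kind for boxes of varying shape underlie the multislicing method of B\'enard and He \cite{BH}. The passage from submodularity to convexity is modelled on $L$-convexity \cite{Mu,Hi}, and we use King's description of semistability \cite{Ki}. Finishing with a spectral gap once the entropy is nearly full is familiar from \cite{BG,LMW,BH}.

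\subsection{Applications}

\subsubsection{Quadratic forms}
The following complements the count of integral frames with Gram matrix in a fixed set \cite[Corollary 1.1]{GW}.

\begin{cor}\label{cor:forms}
Let $1\le p\le q$ and $n=p+q\ge3$. For almost every pair $Q,Q'$ of forms of signature $(p,q)$ and determinant $(-1)^q$,
\[
\min_{\gamma\in\SL(n,\Z),\ \|\gamma\|<T}\|Q\circ\gamma-Q'\|
=T^{-\frac{2p(q-1)}{(n-1)(n+2)}+o(1)}.
\]
The same holds for every lattice in $\SL(n,\R)$.
\end{cor}

\subsubsection{Quadrics}
\begin{cor}\label{cor:quadrics}
Let $Q$ have signature $(p+1,q)$, where $p,q\ge1$ and $p+q\ge3$, and let $\Gamma$ be a lattice in $\SO(Q)^\circ$. For almost every pair $x,y$ on the quadric $\{Q=1\}$,
\[
\dist(x\Gamma_T,y)=T^{-\frac{pq-\min(p,q)}{p+q}+o(1)}.
\]
\end{cor}
For $q=1$ the quadric is de Sitter space. The exponent is therefore the same for all hyperbolic manifolds of finite volume and a given dimension, however small their first eigenvalue.

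\subsubsection{The determinant variety and actions by translations}
\begin{cor}\label{cor:det}
\begin{itemize}
\item[(i)] Let $n\ge2$ and let $\Gamma$ be a lattice in $\SL(n,\R)\times\SL(n,\R)$. For almost every $x,y\in\SL(n,\R)$,
\[
\min_{(\gamma_1,\gamma_2)\in\Gamma_T}\|\gamma_1^{-1}x\gamma_2-y\|=T^{-\frac{n}{n+1}+o(1)}.
\]
\item[(ii)] Let $L$ be a connected noncompact simple matrix group with growth exponent $a_L$, and let $\Lambda,\Lambda'$ be lattices in $L$. For almost every $x,y\in L/\Lambda'$,
\[
\min_{\gamma\in\Lambda_T}\dist(\gamma^{-1}x,y)=T^{-a_L/\dim L+o(1)}.
\]
\end{itemize}
\end{cor}
Part (i) settles the real case of the problem from \cite{GGN1} mentioned above.

\section{Notation and statement of results}

\subsection{The general setup}
Let $G\subset\GL(n,\R)$ be a connected semisimple Lie group, and $\|\cdot\|$ a norm on the space of matrices. Let $\Gamma$ be a lattice in $G$ and $\pi:G\to X=G/\Gamma$ the quotient map. The Haar measure $m$ is normalized so that $X$ has measure one. Let $H\neq G$ be a closed subgroup with Haar measure $\lambda$, let $\tau:G\to V=H\backslash G$ be the quotient map, and let $d=\dim V$. Balls $B(y,\delta)$ and null sets in $V$ refer to a fixed Riemannian metric. We use the following hypotheses.

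\begin{itemize}
\item[{\bf R}] {\bf Reductive stabilizer.} The group $H$ has finitely many components and is invariant under a Cartan involution of $G$. Its Lie algebra $\fh$ has a noncompact simple ideal.
\item[{\bf F}] {\bf Full projections.} No noncompact simple ideal of $\fh$ lies in a proper ideal of $\fg$.
\item[{\bf D1}] {\bf Regular volume growth.} Put $H_T[g_1,g_2]=\{h\in H:\|g_1hg_2\|<T\}$. For all $g_1,g_2\in G$,
\[
\lim_{\vre\to0}\ \limsup_{T\to\infty}\frac{\lambda(H_{(1+\vre)T}[g_1,g_2])}{\lambda(H_T[g_1,g_2])}=1.
\]
\end{itemize}

By Mostow's theorem, every reductive algebraic subgroup satisfies the first part of R. Condition F is automatic when $G$ is simple. Condition D1 is a weak form of the condition of that name in \cite{GW}. It holds for connected semisimple $H$, because then $\lambda(H_T)\sim CT^a(\log T)^k$ for every norm \cite{GW,Mau}. \emph{Conditions R and F are assumed from now on, except in \S\ref{sec:examples}.}

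We give $\fg$ the inner product defined by the Cartan involution, and put $\fq=\fh^\perp$. Let $H^\circ=K\exp(\fa^+)K$ be the Cartan decomposition of the identity component, and let $2\rho$ be the sum of the positive roots of $\fa$ in $\fh$, with multiplicities. Let $\chi(Y)$ be the largest eigenvalue of the matrix $Y\in\fa$. In Cartan coordinates $\lambda$ has density $\prod_{\alpha>0}\sinh^{m_\alpha}\alpha(Y)$. Hence
\begin{equation}\label{eq:a}
\lambda(H_T)=T^{a+o(1)},\qquad a=\max\{2\rho(Y):Y\in\fa^+,\ \chi(Y)\le1\}.
\end{equation}
The second part of R says exactly that $a>0$.

\subsection{Density and equidistribution}

\begin{thm}\label{thm:exponent}
For almost every $(x,y)\in V\times V$,
\[
\lim_{T\to\infty}\frac{\log\dist(x\Gamma_T,y)}{\log T}=-\frac ad .
\]
\end{thm}

\begin{thm}\label{thm:count}
Suppose that $H$ is connected and D1 holds. Let $0<\sigma<a/d$, and let $\delta_T\to0$ with $\delta_T\ge T^{-\sigma}$. Then
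\[
\frac{N_T(B(y,\delta_T),x)}{\til N_T(B(y,\delta_T),x)}\longrightarrow1
\]
in measure, as a function of $(x,y)$, on every compact subset of $V\times V$.
\end{thm}

By Theorem \ref{thm:exponent}, the conclusion of Theorem \ref{thm:count} fails for $\delta_T=T^{-\sigma}$ with $\sigma>a/d$.

\subsection{The dual statement}
For a random element $g$ of $G$ with density $f$, put
\[
k_g(\pi(g_1),\pi(g_2))=\sum_{\gamma\in\Gamma}f(g_2\gamma g_1^{-1}).
\]
Thus $k_g(x,\cdot)$ is the density of $gx$, and $k_g$ has integral one in each variable. The map $f\mapsto k_g(x,\cdot)$ is a contraction in $L^1$. Distinct random factors in a product are always independent. We write $e^Y$ for $\exp Y$.

\begin{thm}\label{thm:dual}
Let $v\in\fq$ and $h,h'\in H^\circ$ be random, with compactly supported, absolutely continuous laws. Let $\sigma>0$ and let $t\to\infty$ along a sequence. Suppose that $\delta_t\to0$, $\delta_t\ge e^{-\sigma t}$, $Y_t\in\fa^+$, and $Y_t/t\to Y$ with $2\rho(Y)>\sigma d$. Then
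\[
g_t=\exp(\delta_tv)\,h\,e^{Y_t}h'\qquad\text{satisfies}\qquad \|k_{g_t}-1\|_{L^1(X\times X)}\to0 .
\]
\end{thm}

\section{Duality}\label{sec:duality}

In this section we deduce Theorems \ref{thm:exponent} and \ref{thm:count} from Theorem \ref{thm:dual}. The following standard fact is our only spectral input.

\begin{lemma}\label{lem:mix}
Let $Y\in\fa^+$ with $\rho(Y)>0$. There is $c>0$ with the following property. If $h,h'\in H^\circ$ have smooth compactly supported densities, then averaging over $he^{rY}h'$ is an operator of norm $O(e^{-cr})$ on $L^2_0(X)$, for $r\ge0$.
\end{lemma}

\begin{proof}
Let $H_1$ be a noncompact simple factor of $H^\circ$ in which $Y$ has a nonzero component. By F, it projects nontrivially to every simple factor of $G$. In particular $G$ has no compact factors. A finite cover of $X$ is a product of quotients by irreducible lattices, and each of these has a strong spectral gap (see \cite[\S3]{KM} and \cite[Introduction]{KS}). So a dense set of vectors in $L^2_0(X)$ has matrix coefficients in $L^p(H_1)$, for some $p<\infty$. By \cite{CHH}, matrix coefficients of $H_1$-smooth vectors then decay exponentially on $H_1$, with constants given by $H_1$-Sobolev norms. Averaging over $h$ or $h'$ bounds these norms by the $L^2$ norm. The other components of $Y$ commute with $H_1$ and do not change them.
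\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
Passing to a finite cover of $V$, we assume that $H$ is connected. Let $x=\tau(g_1)$ and $y=\tau(g_2)$, with $g_1,g_2$ in a compact set. If $\gamma\in\Gamma_T$ and $\dist(x\gamma,y)<\delta$, then $g_2\gamma^{-1}g_1^{-1}$ lies in
\[
\{e^vh:\ v\in\fq,\ |v|\le C\delta,\ h^{-1}\in H_{CT}\}.
\]
This set has measure $O(\delta^dT^{a+o(1)})$. By unfolding, so does the set of pairs $(g_1,g_2)$ for which such a $\gamma$ exists. Take $T=2^j$ and $\delta=T^{-a/d-\vre}$. The Borel--Cantelli lemma gives $\dist(x\Gamma_T,y)\ge T^{-a/d-o(1)}$ almost everywhere.

For the converse, fix $0<\sigma<a/d$ and $\vre>0$. By \eqref{eq:a} and the opposition involution, there is $Y\in\fa^+$ with $2\rho(Y)=a$ and $\chi(-Y)\le1$. Apply Theorem \ref{thm:dual} with smooth densities, $t\in\mathbb N$, $\delta_t=e^{-\sigma t}$ and $Y_t=tY$. For large $t$, the set $\cE_t=\{k_{g_t}>0\}$ has measure at least $1/2$.

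Let $A_t$ be the operator of Lemma \ref{lem:mix} with $r=\vre t$. Then $A_t\otimes A_t$ has norm $O(e^{-c\vre t})$ on $L^2_0(X\times X)$. So $(A_t\otimes A_t)1_{\cE_t}$ vanishes only on a set of measure $O(e^{-2c\vre t})$. By Borel--Cantelli, for almost every $(g_1,g_2)$ and all large $t$ there are $h_1,h_2\in H$ with $\|h_i^{\pm1}\|\le e^{C\vre t}$ and $(h_1\pi(g_1),h_2\pi(g_2))\in\cE_t$. This gives $\gamma\in\Gamma$ with
\[
g_2\gamma^{-1}g_1^{-1}=e^{v}h,\qquad |v|\le e^{-(\sigma-C'\vre)t},\quad h\in H,\quad \|h^{-1}\|\le e^{(1+C'\vre)t}.
\]
Hence $\|\gamma\|\ll e^{(1+C'\vre)t}$ and $\dist(x\gamma,y)\ll e^{-(\sigma-C'\vre)t}$. Let $\vre\to0$ and $\sigma\to a/d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Fix $g_1^0,g_2^0\in G$ and $\vre>0$. Let $\Omega\subset\fq$ be the ellipsoid that corresponds, under $v\mapsto\tau(e^vg_2^0)$, to the unit ball in the tangent space. Put
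\[
F_T=H_T[(g_1^0)^{-1},g_2^0]^{-1},\qquad
\cE^\pm=\exp\big((1\pm\vre)\delta_T\Omega\big)\,F_{(1\pm\vre)T}.
\]
For $(g_1,g_2)$ near $(g_1^0,g_2^0)$ and $T$ large,
\[
\cE^-\subset\{g_2g^{-1}g_1^{-1}:\ g\in G_T,\ \tau(g_1)g\in B(\tau(g_2),\delta_T)\}\subset\cE^+ .
\]
In the coordinates $e^vh$, with $v$ small, $m$ has the form $J(v)\,dv\,d\lambda(h)$ with $J$ continuous and positive. By D1, $m(\cE^+)/m(\cE^-)$ is therefore close to $1$ when $\vre$ is small and $T$ is large. So it suffices to show that $k_g\to1$ in $L^1$, where $g=\exp(\delta_Tv)h_0$, with $v$ uniform in a fixed ellipsoid and $h_0$ uniform in $F_{(1\pm\vre)T}$.

Let $h,h'\in H$ have smooth densities supported near the identity. By D1, replacing $h_0$ by $hh_0h'$ changes its law arbitrarily little in total variation, if the supports are small enough and $T$ is large. Write $h_0=k_1e^{Y}k_2$ with $k_i\in K$ and $Y\in\fa^+$. Then $|Y|\ll\log T$. Fix $a'$ with $\sigma d<a'<a$. The event $2\rho(Y)\le a'\log T$ has probability at most $T^{a'-a+o(1)}$.

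Condition on a value of $h_0$ outside this event, and apply Theorem \ref{thm:dual} with $t=\log T$. The convergence is uniform in that value. Indeed, along any sequence of values we may assume that $Y/t$ converges and that the densities of $hk_1$ and $k_2h'$ converge in $L^1$. Averaging over $h_0$ completes the proof.
\end{proof}

\section{Basics}\label{sec:basics}

\subsection{Information}
For a random $g\in G$ with bounded, compactly supported density, put
\[
\cI(g)=\int_{X\times X}k_g\log k_g .
\]
If $x\in X$ is uniformly distributed and independent of $g$, then $-\cI(g)$ is the conditional entropy of $gx$ given $x$. We write $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information.

For $t\ge1$, call $g$ \emph{$t$-moderate} if its density is at most $e^{Ct}$ and $\|g^{\pm1}\|\le e^{Ct}$. The constant $C$ will always be independent of $t$.

\begin{lemma}\label{lem:cont}
If $g,g'$ are $t$-moderate and their laws are at total variation distance $\vre$, then $|\cI(g)-\cI(g')|\ll t\vre+\sqrt\vre$. If $g$ takes values in a fixed compact set and has density at most $M$, then $\cI(g)\le\log M+O(1)$.
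\end{lemma}

\begin{proof}
Put $\operatorname{ht}(x)=2+\min\{\|g_1\|+\|g_1^{-1}\|:\pi(g_1)=x\}$. The function $\log\operatorname{ht}$ is integrable, because the distance to a base point has exponential tails \cite[\S5]{KM}. Since $\#\Gamma_T$ grows polynomially, a $t$-moderate $g$ satisfies $k_g(x,\cdot)\le(e^t\operatorname{ht}(x))^{C'}$. For $u,u'\in[0,M]$ with $M\ge1$,
\[
|u\log u-u'\log u'|\ll|u-u'|(1+\log M)+|u-u'|^{1/2}.
\]
Integrate this, using $\|k_g(x,\cdot)-k_{g'}(x,\cdot)\|_1\le2\vre$ for each $x$. The second assertion follows from $k_g(x,\cdot)\le M\operatorname{ht}(x)^{C'}$.
\end{proof}

The same continuity estimate holds for entropy with respect to $m$, for $t$-moderate elements of a fixed compact set.

\begin{lemma}\label{lem:info}
Let $y,y'$ be bounded random elements of $G$.
\begin{itemize}
\item[(i)] $\cI(ygy')\le\cI(g)$, with equality if $y$ and $y'$ are constant.
\item[(ii)] $\cI(g)-\cI(yg)=I(y;ygx\mid x)$.
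\item[(iii)] $\cI(y'yg)+\cI(g)\ge\cI(yg)+\mathbb E_y\,\cI(y^{-1}y'y\,g)$, where $y$ is held fixed inside the last term.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the invariance of the measure on $X$ and the convexity of $u\log u$. Part (ii) follows from the equality case of (i). In the same way,
\[
I(y;y'ygx\mid x)=\mathbb E_y\,\cI(y^{-1}y'y\,g)-\cI(y'yg).
\]
By the data processing inequality this is at most $I(y;ygx\mid x)$, which proves (iii).
\end{proof}

\subsection{Gaussian neighborhoods}
Fix an orthogonal decomposition $\fg=\fg_0\oplus\dots\oplus\fg_l$, where $\fg_0=\fh$ and the other summands are irreducible $\fh$-submodules of $\fq$. A \emph{depth} is a vector $s=(s_1,\dots,s_l)$ with
\[
0<\max s_i\le2\min s_i .
\]
Depths form a convex set. We put $s_0=0$.

Fix $\eta>0$, and let $S=S_{t,s}$ be the operator equal to $e^{-t(\eta+s_i)}$ on $\fg_i$. If $[\fg_i,\fg_j]$ has a nonzero component in $\fg_k$, then $s_k\le s_i+s_j$. So $|S^{-1}[S\omega,S\omega']|\ll e^{-\eta t}|\omega||\omega'|$, and the Campbell--Hausdorff formula gives
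\begin{equation}\label{eq:bch}
\exp(S\omega)\exp(S\omega')=\exp S\big(\omega+\omega'+O(t^2e^{-\eta t})\big)\qquad(|\omega|,|\omega'|\ll t).
\end{equation}
For a covariance $\Sigma\ge0$ on $\fg$, put $w_\Sigma=\exp(S\omega)$, where $\omega$ is a centered Gaussian vector with covariance $\Sigma$, conditioned on $|\omega|\le t$.

For $Y\in\fa^+$, let $\fn_Y\subset\fh$ be the sum of the root spaces with $\alpha(Y)>0$. For each of these finitely many subalgebras $\fn$, fix a random $u\in\exp\fn$ with smooth, compactly supported density. For $Z\in\fa$, put $u_Z=e^Zue^{-Z}$.

\begin{prop}\label{prop:limit}
Fix $\fn$ and $c>0$. Let $t\to\infty$ along a sequence, with bounded depths $s=s(t)$, and with $Z=Z(t)=O(t)$ satisfying $\alpha(Z)\ge ct$ for the roots $\alpha$ of $\fn$. Along a subsequence, $\cI(w_\Sigma u_Z)-\cI(w_{\Id}u_Z)$ converges to a function $\psi(\Sigma)$, locally uniformly in $\Sigma>0$. For all $A,B\ge0$,
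\begin{gather}
\psi(\Sigma+A+B)+\psi(\Sigma)\ge\psi(\Sigma+A)+\psi(\Sigma+B),\label{eq:super}\\
0\le\psi(\Sigma)-\psi(\Sigma+A)\le\tfrac12\log\big(\det(\Sigma+A)/\det\Sigma\big).\label{eq:lip}
\end{gather}
Moreover:
\begin{itemize}
\item[(a)] $\psi(\Sigma)$ depends only on the image of $\Sigma$ on $\fg/\fn$.
\item[(b)] Let $z_t\in G$ be a constant element of $\exp\fn$, or a sequence centralizing $\fn$. If $S^{-1}\Ad(z_t)S\to P\in\GL(\fg)$, then $\psi(P\Sigma P^*)=\psi(\Sigma)$.
\end{itemize}
\end{prop}

\begin{proof}
Write $\approx$ when two laws are exponentially close in total variation, uniformly for $\Sigma>0$ and $A,B\ge0$ in compact sets. By Lemma \ref{lem:cont}, such a replacement changes $\cI$ by $o(1)$.

The density of $w_\Sigma$ at $\exp(S\omega)$, for $|\omega|\le t$, is proportional to the Gaussian density at $\omega$, up to a factor $1+O(te^{-\eta t})$. By \eqref{eq:bch}, multiplication by $\exp(S\omega')$ on either side translates $\omega$ by $\omega'$, up to an exponentially small error. Since $m$ is bi-invariant, it follows that
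\[
w_Aw_\Sigma\approx w_\Sigma w_A\approx w_{\Sigma+A},\qquad y^{-1}w_By\,w_\Sigma\approx w_{\Sigma+B}
\]
for every value $y$ of $w_A$. Also $zu_Zz'\approx u_Z$ for bounded $z,z'\in\exp\fn$, because conjugation by $e^{-Z}$ contracts $\fn$ exponentially.

The first inequality in \eqref{eq:lip} now holds up to $o(1)$ by Lemma \ref{lem:info}(i). For the second, Lemma \ref{lem:info}(ii) and data processing give
\[
\cI(w_\Sigma u_Z)-\cI(w_Aw_\Sigma u_Z)\le I(w_A;w_Aw_\Sigma).
\]
The right side is the entropy of $w_Aw_\Sigma$ minus that of $w_\Sigma$. This equals the right side of \eqref{eq:lip} up to $o(1)$. These two bounds give asymptotic equicontinuity, and hence a convergent subsequence. Lemma \ref{lem:info}(iii) gives \eqref{eq:super}. Conjugating by $z_t$ gives (b).

If the range of $A$ lies in $\fn$, then $w_Au_Z\approx u_Z$, so $\psi(\Sigma+A)=\psi(\Sigma)$. Suppose that $\Sigma$ and $\Sigma'$ have the same image on $\fg/\fn$. For each $\vre>0$ there is such an $A$ with $\Sigma'\le(1+\vre)\Sigma+A$. Hence $\psi(\Sigma')\ge\psi((1+\vre)\Sigma)$. Letting $\vre\to0$ and exchanging the two covariances gives (a).
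\end{proof}

\section{A convexity principle}\label{sec:convex}

Let $W$ be a real vector space and $\cX$ a subspace of $\End W$. Let $\Delta\in\End W$ be diagonalizable with rational eigenvalues, and suppose $[\Delta,\cX]\subset\cX$. We call $(\Delta,\cX)$ \emph{semistable} if $\tr\Delta=0$ and $\tr(\Delta|M)\ge0$ for every subspace $M\subset W_\C$ invariant under $\Delta$ and $\cX$.

\begin{prop}\label{prop:convex}
Let $(\Delta,\cX)$ be semistable. Given a covariance $\Sigma_0>0$ on $W$ and $C,\vre>0$, there is $\ell>0$ with the following property. Suppose that a function $\psi$ of covariances $\Sigma>0$ satisfies \eqref{eq:super}, is invariant under $\exp\cX$, and satisfies $|\psi(\Sigma)-\psi(\Sigma')|\le Cr$ whenever $e^{-r}\Sigma\le\Sigma'\le e^r\Sigma$. Then
\[
\psi\big(e^{\ell\Delta}\Sigma_0e^{\ell\Delta^*}\big)\ge\psi(\Sigma_0)-\vre\ell .
\]
\end{prop}

\begin{proof}
Choose a basis $X_1,\dots,X_k$ of $\cX$ consisting of eigenvectors of $\ad\Delta$. The eigenspaces of $\Delta$ in $W_\C$ and the maps $X_i$ between them form a quiver representation. It is semistable in the sense of King, for the weights given by the eigenvalues. By \cite[Proposition 6.5]{Ki}, each of its stable Jordan--H\"older factors has a Hermitian metric, with the eigenspaces orthogonal, in which $\sum[X_i,X_i^*]=\Delta$. Rescaling the factors makes the blocks of $X_i$ between different factors arbitrarily small. So, given $\vre_1>0$, there is a metric on $W_\C$ with
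\begin{equation}\label{eq:moment}
\Delta=\Delta^*,\qquad\Big|\Delta-\sum_i[X_i,X_i^*]\Big|\le\vre_1 .
\end{equation}
Here $W_\C$ is regarded as a real Euclidean space, and $|\cdot|$ is the Hilbert--Schmidt norm. Pull $\psi$ back to covariances on $W_\C$ by the real part map $W_\C\to W$. This preserves the hypotheses. By the Lipschitz bound we may take $\Sigma_0=\Id$, at a cost independent of $\ell$ and $\psi$.

For $L>0$ put
\[
\til\psi(\Sigma)=\frac1L\int_0^L\psi(e^r\Sigma)\,dr .
\]
This function satisfies the same hypotheses, and $|\til\psi-\psi|\le CL$. For an invertible $g$, let $F(x)=\til\psi(g\operatorname{diag}(e^{x_i})g^*)$. By \eqref{eq:super}, the distributions $F_{ij}=\partial_i\partial_jF$ are nonnegative for $i\ne j$. Moreover $\sum_j\partial_jF=L^{-1}(\psi(e^L\Sigma)-\psi(\Sigma))$, so $|\sum_jF_{ij}|\le2C/L$. Therefore
\[
\sum_{i,j}a_ia_jF_{ij}=\sum_ia_i^2\sum_jF_{ij}-\sum_{i<j}(a_i-a_j)^2F_{ij}\le\frac{2C}{L}\sum_i a_i^2 .
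\]
So $r\mapsto\til\psi(ge^{rA}g^*)-C|A|^2r^2/L$ is concave for every symmetric $A$. It follows that for every $g$ there is a symmetric $\xi$, with $|\xi|\le C$, such that
\begin{equation}\label{eq:grad}
\til\psi(ge^Ag^*)\le\til\psi(gg^*)+\tr(\xi A)+C|A|^2/L\qquad\text{for all symmetric }A.
\end{equation}
This is immediate where $\til\psi$ is differentiable. Such points are dense by Rademacher's theorem, and the general case follows by taking limits.

Take $g=e^{r\Delta}$, which normalizes $\cX$. For $X\in\cX$ and $\zeta\in\R$ we have $\til\psi(ge^{\zeta X}e^{\zeta X^*}g^*)=\til\psi(gg^*)$, and
\[
\log(e^{\zeta X}e^{\zeta X^*})=\zeta(X+X^*)+\tfrac12\zeta^2[X,X^*]+O(\zeta^3).
\]
Add the inequalities \eqref{eq:grad} for $\zeta$ and $-\zeta$, and let $\zeta\to0$. This gives
\[
\tr(\xi[X,X^*])\ge-2C|X+X^*|^2/L .
\]
By \eqref{eq:moment}, $\tr(\xi\Delta)\ge-C\vre_1-C_1/L$, where $C_1$ depends only on $C$ and the metric. By \eqref{eq:grad}, the Lipschitz function $r\mapsto\til\psi(e^{2r\Delta})$ has derivative $2\tr(\xi\Delta)$ wherever it is differentiable. Hence
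\[
\psi(e^{2\ell\Delta})-\psi(\Id)\ge-2\ell(C\vre_1+C_1/L)-2CL .
\]
Choose $\vre_1$ small, then $L$ large, and then $\ell$ large.
\end{proof}

\section{Highest weight modules}\label{sec:modules}

In this section $\fs$ is a complex semisimple Lie algebra with a Borel subalgebra $\fb$. All modules are finite-dimensional and carry a Hermitian metric invariant under a fixed compact form. Root vectors are normalized by $[e_\alpha,e_\alpha^*]=\alpha^\vee$. Let $h_\alpha$ be the Coxeter number of the simple factor containing $\alpha$.

Let $U$ be a nontrivial irreducible module with highest weight $\mu$ and highest weight vector $e$. Put
\[
\Phi_U=\{\alpha>0:\mu(\alpha^\vee)>0\},\qquad
b_U=\sum_{\alpha\in\Phi_U}\frac{\alpha^\vee}{h_\alpha},\qquad
n_U=\sum_{\alpha>0}\alpha(b_U).
\]
A positive root is positive on $b_U$ if it lies in $\Phi_U$, and vanishes on $b_U$ otherwise. Also $n_U=n_{U^*}$. For a $\fb$-submodule $M\subset U$ put
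\[
\Psi(M)=\{\alpha\in\Phi_U:e_\alpha^*e\in M\},\qquad i(M)=\sum_{\alpha\in\Psi(M)}\alpha(b_U).
\]
If $\Pi_M$ is the orthogonal projection onto $M$, then
\begin{equation}\label{eq:flux}
\tr(\alpha^\vee|M)=\tr(\Pi_M[e_\alpha,e_\alpha^*])=|[e_\alpha,\Pi_M]|^2\ge0\qquad(\alpha>0).
\end{equation}

Put $\beta_U=b_U$ if $U$ is self-dual, and $\beta_U=b_U+b_{U^*}$ otherwise. Our goal is the following inequality.

\begin{prop}\label{prop:module}
Let $j\ge1$, with $j\ge2$ if $U$ is symplectic. Let $\kappa$ be $j-1$, $j$ or $j+1$, according as $U$ is orthogonal, not self-dual, or symplectic. For every $\fb$-submodule $0\ne M\ne U$,
\[
j\tr(\beta_U|M)+n_U-i(M)\ge\frac{n_U}{\dim U}\,(\codim M+\kappa).
\]
\end{prop}

We need two lemmas.

\begin{lemma}\label{lem:gap}
In any module, a vector $v$ of weight zero that is orthogonal to the invariants satisfies $\sum_{\alpha>0}|e_\alpha v|^2/h_\alpha\ge|v|^2$.
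\end{lemma}

\begin{proof}
We may assume that $\fs$ is simple with Coxeter number $h$, that the module is irreducible with highest weight $\nu\ne0$, and that $|v|=1$. Let long roots have squared length $2$, and short roots (if any) squared length $2/c$. Put $c=1$ if there are none. Let $D_{\rm l}$ and $D_{\rm s}$ be the sums of $|e_\alpha v|^2$ over the long and the short positive roots. Let $\varrho$ and $\varrho_{\rm l}$ be the half sums of all positive roots and of the long ones. The Casimir operator gives
\[
2D_{\rm l}+2D_{\rm s}/c=\langle\nu,\nu+2\varrho\rangle .
\]

Suppose first that the long roots are not weights. Then $D_{\rm l}=0$, and the dominant short root $\vartheta$ is a weight. Since $\vartheta^\vee=c\vartheta$ is the highest coroot, and has height $h-1$,
\[
D_{\rm s}\ge\tfrac c2\langle\vartheta,\vartheta+2\varrho\rangle=1+\varrho(\vartheta^\vee)=h .
\]

Otherwise the highest root is a weight. The long roots define a subalgebra, and $\varrho_{\rm l}$ is dominant. The Casimir operator of this subalgebra therefore gives $2D_{\rm l}\le\langle\nu,\nu+2\varrho_{\rm l}\rangle$. The half sum of the positive coroots is $\varrho^\vee=c\varrho-(c-1)\varrho_{\rm l}$. Hence
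\[
D_{\rm l}+D_{\rm s}=c(D_{\rm l}+D_{\rm s}/c)-(c-1)D_{\rm l}\ge\tfrac12|\nu|^2+\nu(\varrho^\vee)\ge1+(h-1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:average}
For every $\fb$-submodule $M\subset U$ we have $i(M)\le\#\Psi(M)$.
\end{lemma}

\begin{proof}
Let $\Psi=\Psi(M)$. If $\alpha\in\Psi$, $\beta>0$ and $\alpha-\beta\in\Phi_U$, then $\alpha-\beta\in\Psi$, because $e_\beta e_\alpha^*e=[e_\beta,e_\alpha^*]e$. We use only this property, so we may assume that $\fs$ is simple, with Coxeter number $h$.

Let $P$ run over the planes spanned by two roots. Let $h_P$ be the number of positive roots in $P$, and put $b_P=\sum_{\beta\in\Phi_U\cap P}\beta^\vee$. For each root $\alpha$ we have $\sum_{\beta>0}\cos^2(\alpha,\beta)=h/2$, by Schur's lemma for the Weyl group. The same identity holds in each $P\ni\alpha$, with $h_P$ in place of $h$. So $h-2=\sum_{P\ni\alpha}(h_P-2)$. For $\alpha\in\Phi_U$ we also have $h\alpha(b_U)-2=\sum_{P\ni\alpha}(\alpha(b_P)-2)$. Therefore
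\[
h\sum_{\alpha\in\Psi}(\alpha(b_U)-1)=\sum_P\ \sum_{\alpha\in\Psi\cap P}(\alpha(b_P)-h_P).
\]
Here are the values $\alpha(b_P)$, for $\alpha\in\Phi_U\cap P$ in order of height in $P$, in all cases where this set is nonempty.
\[
\begin{array}{c|c|l}
\text{type}&h_P&\text{values}\\ \hline
A_1\times A_1&2&(2),\ (2,2)\\
A_2&3&(2,2,4),\ (3,3)\\
B_2&4&(2,2,4,6),\ (4,4,4),\ (3,3,6)\\
G_2&6&(2,2,4,6,8,10),\ (5,5,5,5,10),\ (3,3,6,9,9)
\end{array}
\]
The values on $\Psi\cap P$ form an initial segment of one of these lists. Every initial segment has mean at most $h_P$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:module}]
Write $q=\dim U$, $p=\dim M$, $n=n_U$, and
\[
\varphi(M)=q\tr(b_U|M),\qquad Q(M)=\varphi(M)-q\,i(M)+np .
\]
The vectors $e$ and $e_\alpha^*e$, $\alpha\in\Phi_U$, form a basis of $\fs e$. So Lemma \ref{lem:average} gives
\[
n\le\dim\fs e-1\le q-1,\qquad i(M)\le\min(n,p-1)\quad(M\ne0).
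\]
We claim that:
\begin{itemize}
\item[(a)] $\varphi\ge q-p$ and $Q\ge q-p$, if $M\ne0$;
\item[(b)] $\varphi\ge q-1$, if $0\ne M\ne U$ and $U$ is self-dual;
\item[(c)] $\varphi+Q\ge3n$, if $0\ne M\ne U$ and $U$ is symplectic.
\end{itemize}

Suppose first that $M$ is invariant under the parabolic subalgebra $\fp$ stabilizing $\C e$. Then $[e_\alpha,\Pi_M]=0$ for positive $\alpha\notin\Phi_U$. Apply Lemma \ref{lem:gap} to $\Pi_M-\frac pq\Id\in\End U$. With \eqref{eq:flux}, this gives
\[
\varphi\ge p(q-p),\qquad\text{and hence}\qquad Q\ge(q-p)(p-i(M)).
\]
This proves (a) and (b). For $M\ne U$ it also gives $Q\ge q-1-i(M)\ge q-1-n$.

For (c), let $\omega$ be the symplectic form. If $2\mu$ is not a root, then $\omega(Ze,e)=0$ for all $Z\in\fs$. So $2\omega(Ze,Z'e)=\omega([Z,Z']e,e)=0$, and $\fs e$ is isotropic. Then $2n\le q-2$, and $\varphi+Q\ge2(q-1)-n\ge3n$. If $2\mu$ is a root, then $U$ is the standard module of a factor $\mathfrak{sp}_q$. In that case $b_U=\frac{q-1}q\operatorname{diag}(1,0,\dots,0,-1)$ and $n=q-1$. The submodule $M$ is $\C e$ or $\ker\omega(e,\cdot)$, and in both cases $\varphi=q-1$ and $Q=2(q-1)$. This proves (c).

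Now consider all subspaces $M$ that contain $e$ and are invariant under $b_U$ and the nilradical of $\fp$. For (b) and (c), require also that $M$ lie in the hyperplane orthogonal to $e$ under the invariant bilinear form. This family is closed under sums and intersections, and contains the $\fb$-submodules in question. Extend $i$ to it by
\[
i(M)=\tr\big(\mu(b_U)-b_U\,\big|\,M\cap\fs e\big).
\]
The operator here has nonnegative eigenvalues, so
\[
i(M+M')+i(M\cap M')\ge i(M)+i(M').
\]
The functions $\varphi$ and $p$ satisfy the same relation with equality. So in each of (a)--(c), the subspaces minimizing the left side minus the right side are closed under sums. The largest of them is unique. It is therefore invariant under the connected Levi subgroup of $\fp$, which preserves all the data. Thus it is $\fp$-invariant, and (a)--(c) hold in general.

The inequality to be proved is $jq\tr(\beta_U|M)-q\,i(M)+np\ge\kappa n$. If $U$ is self-dual, its left side is $Q+(j-1)\varphi$. This is at least $(j-1)n$ by (a) and (b), and at least $3n+(j-2)n$ in the symplectic case by (b) and (c).

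If $U$ is not self-dual, put $\varphi^*=q\tr(b_{U^*}|M)$. The trace is the same on the annihilator of $M$ in $U^*$, so (a) for $U^*$ gives $\varphi^*\ge p$. The left side is then
\[
Q+\varphi^*+(j-1)(\varphi+\varphi^*)\ge jq\ge jn.\qedhere
\]
\end{proof}

\section{Semistable directions}\label{sec:semistable}

Let $Y\in\fa^+$ with $\fn=\fn_Y\ne0$, and let $\fl$ be the centralizer of $Y$ in $\fh$. Let $\fh^+$ be the ideal of $\fh$ generated by $\fn$. It is a sum of noncompact simple ideals. Put $\fq'=[\fh^+,\fq]$, and let $\fz$ be the centralizer of $\fh^+$ in $\fg$. Then
\[
\fg=\fh^+\oplus\fq'\oplus\fz,
\]
the sum is orthogonal for the Killing form $B$, and $[\fz,\fq']\subset\fq'$. For $i\ge1$, call $\fg_i$ \emph{active} if it lies in $\fq'$. Otherwise it lies in $\fz$, and we call it \emph{inert}.

The kernel of the action of $\fz$ on $\fq'$ is an ideal of $\fg$ commuting with $\fh^+$. By F it is zero. Thus \emph{$\fz$ acts faithfully on $\fq'$}. Since $H\ne G$, it follows that $\fq'\ne0$.

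Let $\fd$ be the sum of some of the inert summands, possibly none. Let $R$ be the operator equal to $1$ on $\fq'$, to $2$ on $\fd$, and to $0$ on $\fh$ and the other summands. Let $E$ be the centralizer of $\fn$ in $\fq'$. For $X\in E$ define $\overline X\in\End\fg$ by
\[
\overline XZ=\begin{cases}
[X,Z]&\text{if }Z\in\fh,\\
\text{the $\fd$-component of }[X,Z]&\text{if }Z\in\fq',\\
0&\text{if $Z$ lies in an inert summand.}
\end{cases}
\]
Let $\cX$ be the space of operators on $\fg/\fn$ spanned by $\ad\fn$ and the $\overline X$.

\begin{prop}\label{prop:semistable}
There is $b\in\fa\cap\fh^+$, centralizing $\fl$, such that $2\rho(b)=\tr R$ and $(\ad b+R,\cX)$ is semistable on $\fg/\fn$.
\end{prop}

\begin{proof}
Apply \S\ref{sec:modules} to $\fs=\fh^+_\C$, with a Cartan subalgebra inside $\fl_\C$ and with $\fb\subset(\fl+\fn)_\C$. Let $U$ run over the isomorphism types of irreducible submodules of $\fq'_\C$. Let $\cZ_U\subset E_\C$ be the space of highest weight vectors of type $U$, and put $j_U=\dim\cZ_U$. The Killing form induces a nondegenerate $\fz$-invariant pairing between $\cZ_U$ and $\cZ_{U^*}$. It is symmetric if $U$ is orthogonal and skew if $U$ is symplectic. In the latter case $j_U\ge2$.

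\emph{Step 1: the choice of $b$.}
Order the pairs $\{U,U^*\}$. For a subspace $\fe\subset\fz_\C$, consider the elements of $\fe$ that kill $\cZ_{U'}$ for all $U'$ in earlier pairs. Let $\gamma_U(\fe)$ be the dimension of their image in $\End\cZ_{U^*}$, doubled if $U$ is self-dual. Then $\gamma_U=\gamma_{U^*}$, and $\gamma_U(\fe)$ increases with $\fe$. By faithfulness,
\[
\sum_U\gamma_U(\fe)=2\dim\fe .
\]
Let $\fd^*\subset\fz_\C$ be the $B$-annihilator of $\fh$ and of the summands outside $\fd$. It is dual to $\fd_\C$. Define
\[
\til b=\sum_U\xi_Ub_U,\qquad \xi_U=\frac{j_U\dim U+\gamma_U(\fd^*)}{\tr(b_U|\fn_\C)} .
\]
The denominator is positive, since $\fn_\C$ contains the highest root space of each simple factor of $\fs$. It is at most $n_U$. Hence
\begin{equation}\label{eq:xi}
\tr(\til b|\fn_\C)=\tr R,\qquad \xi_U,\ \xi_{U^*}\ge\frac{j_U\dim U}{n_U}.
\end{equation}

Average $\til b$ over the Weyl group of $\fl_\C$, and let $b$ be the real part of the result. Then $b$ is central in $\fl$ and has rational eigenvalues, so $b\in\fa\cap\fh^+$. For an $\fl_\C$-submodule $M$ of a complexified real module,
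\begin{equation}\label{eq:real}
2\tr(b|M)=\tr(\til b|M)+\tr(\til b|\overline M).
\end{equation}
In particular $2\rho(b)=\tr(b|\fn)=\tr R$. So $\Delta=\ad b+R$ has trace zero on $\fg/\fn$. Also $[\Delta,\cX]\subset\cX$, since $b$ preserves $\fn$ and $E$, and $[R,\overline X]=\overline X$.

\emph{Step 2: reduction.}
Among the subspaces invariant under $\Delta$ and $\cX$, those minimizing $\tr(\Delta|M)$ are closed under sums. The largest one is preserved by every automorphism that commutes with $\Delta$ and normalizes $\cX_\C$. These include $\exp\ad\fl_\C$. They also include the maps acting by scalars $1,z,z^2,z'$ on $\fh/\fn$, $\fq'$, $\fd$ and the remaining summands. So it suffices to consider $\fl_\C$-invariant and $\cX$-invariant subspaces that split accordingly:
\[
M=M_\fh\oplus M'\oplus M_\fd\oplus M'' .
\]
By \eqref{eq:real}, it is enough to show that $\tr(\til b+R\,|M)\ge0$ for all such $M$.

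Let $A$ be the set of roots $\alpha$ of $\fn_\C$ with $e_\alpha^*\notin M_\fh$. The trace of $\til b$ on an ideal of $\fl_\C$ is zero, so $\tr(\til b|M_\fh)=-\tr R+\sum_{\alpha\in A}\alpha(\til b)$. We must therefore prove
\begin{equation}\label{eq:goal}
\tr(\til b|M')+\sum_{\alpha\in A}\alpha(\til b)\ge\codim M'+2\dim\fe,
\end{equation}
where the codimension is taken in $\fq'_\C$, and $\fe\subset\fd^*$ is the annihilator of $M_\fd$.

Fix a composition series of the $\fs$-module $\fq'_\C$. Fix $U$ and put $j=j_U$. The subspace $M'$ induces $\fb$-submodules $M_1,\dots,M_j$ in the factors of type $U$. Inequality \eqref{eq:goal} is the sum over $U$ of the inequalities
\begin{equation}\label{eq:goalU}
\sum_k\tr(\til b|M_k)+\xi_U\sum_{\alpha\in A}\alpha(b_U)\ge\sum_k\codim M_k+\gamma_U(\fe).
\end{equation}
All terms on the left are nonnegative, by \eqref{eq:flux}.

\emph{Step 3: a bound for $\gamma_U(\fe)$.}
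Let $J$ be the number of indices $k$ with $M_k\ne U$. For $Z\in\fe$, $X\in E_\C$ and $v\in M'$,
\[
B([Z,X],v)=B(Z,\overline Xv)=0 .
\]
So $\fe$ maps $\cZ_{U^*}$ into its intersection with the annihilator of $M'$. In the dual composition series, this annihilator induces the annihilators of the $M_k$ in the factors of type $U^*$. Hence the intersection has dimension at most $J$.

Endomorphisms of $\cZ_{U^*}$ with range in a given $J$-dimensional subspace form a space of dimension $Jj$. Those that are skew-adjoint for a nondegenerate symmetric or skew form give dimension $J(J-1)/2$ or $J(J+1)/2$ respectively. Since $J\le j$, in all cases
\begin{equation}\label{eq:gamma}
\gamma_U(\fe)\le J\kappa,
\end{equation}
with $\kappa$ as in Proposition \ref{prop:module}.

\emph{Step 4: proof of \eqref{eq:goalU}.}
If $\alpha\notin A$ is a root of $\fn_\C$, then invariance under the operators $\overline X$ gives $e_\alpha^*\cZ_U\subset M'$. If moreover $\alpha\in\Phi_U$, applying $e_\alpha$ gives $\cZ_U\subset M'$.

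Suppose that $\cZ_U\not\subset M'$. Then $A$ contains every root of $\fn_\C$ that lies in $\Phi_U$. So the second term of \eqref{eq:goalU} equals $j\dim U+\gamma_U(\fd^*)$, which is at least the right side.

Suppose that $\cZ_U\subset M'$. Then every $M_k$ is nonzero. We have $e_\alpha^*\cZ_U\subset M'$ also for the roots of $\fl_\C$, by $\fl_\C$-invariance. Hence $\Phi_U\smallsetminus A\subset\Psi(M_k)$, and
\[
\sum_{\alpha\in A}\alpha(b_U)\ge n_U-i(M_k)\qquad\text{for every }k.
\]
Add the inequalities of Proposition \ref{prop:module} for the $J$ proper submodules. Using $J\le j$, we get
\[
\frac{j\dim U}{n_U}\Big(\sum_k\tr(\beta_U|M_k)+\sum_{\alpha\in A}\alpha(b_U)\Big)\ge\sum_k\codim M_k+J\kappa .
\]
With \eqref{eq:flux}, \eqref{eq:xi} and \eqref{eq:gamma}, this proves \eqref{eq:goalU}.
\end{proof}

\section{The entropy bound}

In this section we prove Theorem \ref{thm:dual}. For $Y\in\fa^+$ and a depth $s$, take $\fn=\fn_Y$ and put
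\[
\cJ(Y,s)=\limsup_{t\to\infty}\frac1t\,\cI(w_{\Id}\,u_{tY}),\qquad |s|=\sum_is_i\dim\fg_i .
\]
Call $(Y,s)$ \emph{admissible} if every summand that is active for $Y$ has the minimal depth $\min_{i\ge1}s_i$.

\begin{prop}\label{prop:entropy}
If $(Y,s)$ is admissible, then
\[
\cJ(Y,s)\le\eta\dim\fg+\max\big(0,\ |s|-2\rho(Y)\big).
\]
\end{prop}

\begin{proof}
We begin with three remarks that hold for all $Y$ and $s$.

(1) $\cJ$ is Lipschitz in $s$, with a constant depending only on $\dim\fg$. Indeed, changing $s$ by at most $1/t$ amounts to a bounded change of $\Sigma$, and \eqref{eq:lip} applies.

(2) If $Y'\in\fa^+$ and $\alpha(Y)>\alpha(Y')$ for all roots $\alpha$ of $\fn_{Y'}$, then $\cJ(Y,s)\le\cJ(Y',s)$. Indeed, $\fn_{Y'}\subset\fn_Y$, and the random element $u'_{tY'}$ attached to $\fn_{Y'}$ satisfies $u_{tY}\approx u'_{tY'}u_{tY}$. Now use Lemma \ref{lem:info}(i).

(3) $\cJ(Y,s)\le\eta\dim\fg+|s|$. This follows from (2) with $Y'=0$ and Lemma \ref{lem:cont}.

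Put $s_*=\min_{i\ge1}s_i$. We argue by induction on $\dim\fn_Y$ and, for a given dimension, on the number of $i\ge1$ with $s_i<2s_*$. If $\fn_Y=0$, the assertion is (3).

Otherwise let $\fd$ be the sum of the summands of depth $2s_*$. They are inert, by admissibility. Take $b$, $R$ and $\cX$ from \S\ref{sec:semistable}, and put $\Delta=\ad b+R$. Define
\[
Y(r)=Y-rb,\qquad s_i(r)=s_i-rR_i,
\]
where $R_i$ is the value of $R$ on $\fg_i$. Since $2\rho(b)=\tr R$, the quantity $|s(r)|-2\rho(Y(r))$ is constant. Let $r_0>0$ be the first time at which one of the following happens:
\begin{itemize}
\item $r=s_*$;
\item a root of $\fn_Y$ vanishes on $Y(r)$;
\item an inert summand outside $\fd$ has depth $2(s_*-r)$.
\end{itemize}
For $r<r_0$ the pair $(Y(r),s(r))$ is admissible, with the same $\fn$ and the same $\fd$. We claim that
\begin{equation}\label{eq:mono}
\cJ(Y,s)\le\cJ(Y(r_1),s(r_1))\qquad(0<r_1<r_0).
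\end{equation}

Let $F_t(r)$ be the value of $\cI(w_{\Id}u_{tY(r)})$ at depth $s(r)$. Given $\vre>0$, take $\ell$ from Proposition \ref{prop:convex}, with $W=\fg/\fn$, $C=\dim\fg$, and $\Sigma_0$ the image of $\Id$. We show that for large $t$,
\begin{equation}\label{eq:step}
F_t(r+\ell/t)\ge F_t(r)-2\vre\ell\qquad(0\le r\le r_1).
\end{equation}
Suppose this fails along a sequence $(t,r_t)$. Apply Proposition \ref{prop:limit} with $Z=tY(r_t)$ and depth $s(r_t)$, and let $\psi$ be the limit. The random element defining $F_t(r_t+\ell/t)$ is $\exp(Se^{\ell R}\omega)\,u_{Z-\ell b}$. Conjugating by $e^{\ell b}$ turns it into $\exp(Se^{\ell\Delta}\omega)\,u_Z$. Hence
\[
F_t(r_t+\ell/t)-F_t(r_t)\longrightarrow\psi\big(e^{\ell\Delta}e^{\ell\Delta^*}\big)-\psi(\Id).
\]

By Proposition \ref{prop:limit}(b), $\psi$ is invariant under $\exp\ad\fn$, which commutes with $S$. For $X\in E$, the element $z_t=\exp(e^{-t(s_*-r_t)}X)$ centralizes $\fn$. In the operator $e^{-t(s_*-r_t)}S^{-1}(\ad X)S$, the block of $\ad X$ from $\fg_j$ to $\fg_k$ is multiplied by
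\[
\exp t\big(s_k(r_t)-s_j(r_t)-(s_*-r_t)\big).
\]
This factor is $1$ for the blocks $\fh\to\fq'$ and $\fq'\to\fd$. It tends to $0$ for every other nonzero block, because $r_1<r_0$. So $S^{-1}\Ad(z_t)S\to\exp\overline X$, and $\psi$ is invariant under $\exp\overline X$.

The invariance group of $\psi$ in $\GL(\fg/\fn)$ is closed, so it contains $\exp\cX$. Propositions \ref{prop:convex} and \ref{prop:semistable} now show that the limit above is at least $-\vre\ell$. This contradiction proves \eqref{eq:step}.

Apply \eqref{eq:step} $\lfloor r_1t/\ell\rfloor$ times. The remaining partial step costs $O(1)$, by the same conjugation and \eqref{eq:lip}. We get $F_t(0)\le F_t(r_1)+2\vre r_1t+O(1)$. Since $\vre$ is arbitrary, \eqref{eq:mono} follows.

If $r_0=s_*$, then $|s(r_1)|\to0$ as $r_1\to r_0$, and \eqref{eq:mono} and (3) give $\cJ(Y,s)\le\eta\dim\fg$. Otherwise, for $0<\vre<1$ the pair $((1-\vre)Y(r_0),s(r_0))$ is admissible and precedes $(Y,s)$ in the induction. Letting $r_1\to r_0$ in \eqref{eq:mono}, and using (1) and (2), we obtain
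\[
\cJ(Y,s)\le\cJ\big((1-\vre)Y(r_0),s(r_0)\big).
\]
Apply the induction hypothesis and let $\vre\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
By approximation in $L^1$, we may assume that $v,h,h'$ have smooth densities. Choose $\vre>0$ so that $Y'=(1-2\vre)Y$ satisfies $2\rho(Y')>\sigma d$. Take $s=(\sigma,\dots,\sigma)$ and $\fn=\fn_Y$. Put $Z=Y_t-\vre tY$, which lies in $\fa^+$ for large $t$, and put
\[
g'=w_{\Id}\,u_{tY'}\,e^{Z}.
\]
By Proposition \ref{prop:entropy}, $\cI(g')\le(\eta\dim\fg+o(1))t$. Let $h_1\in H^\circ$ have a smooth density supported near the identity, and put
\[
\til g=\exp(\delta_tv)\,h\cdot g'\cdot h_1e^{\vre tY}h' .
\]

We first compare $\til g$ with $g_t$. Condition on $w=w_{\Id}$, $u_{tY'}$ and $h_1$. The element $u_1=e^{-Z}u_{tY'}e^Z$ tends to the identity. Write $u_1h_1=p_-p_+$, where $p_+$ lies in the maximal unipotent subgroup of $H^\circ$ defined by the positive roots, $p_-$ lies in the opposite minimal parabolic subgroup, and both are small. Then
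\[
\til g=\exp(\delta_tv)\,h\,w\,(e^Zp_-e^{-Z})\;e^{Y_t}\,(e^{-\vre tY}p_+e^{\vre tY})\,h' .
\]
The $\fq$-component of $\log w$ is $o(\delta_t)$, and its $\fh$-component is $o(1)$. So right multiplication by $w$ changes the coordinates $(v,h)$ of $\exp(\delta_tv)h$ by $o(1)$, and hence changes its law by $o(1)$ in total variation. The two elements in parentheses stay small, because $Z$ and $Y$ are dominant. They change the laws of $h$ and $h'$ only slightly. Thus, given $\vre_1>0$, we can choose the support of $h_1$ so that $\|k_{\til g}-k_{g_t}\|_1\le\vre_1+o(1)$.

Let $A_t$ be the operator that averages over $h_1e^{\vre tY}h'$, acting on the first variable of $X\times X$. The left factor $\exp(\delta_tv)h$ only averages in the second variable, so
\[
\|k_{\til g}-1\|_1\le\|A_tk_{g'}-1\|_1 .
\]
Take $c$ from Lemma \ref{lem:mix}. Write $k_{g'}=k_1+k_2$, where $k_1$ is the restriction of $k_{g'}$ to the set $\{k_{g'}\le e^{c\vre t}\}$. Since $u\log u\ge-1$,
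\[
\|k_1\|_2\le e^{c\vre t/2},\qquad \|k_2\|_1\le\frac{\cI(g')+1}{c\vre t}.
\]
By Lemma \ref{lem:mix}, $A_tk_1$ differs from the mean of $k_1$ in the first variable by $O(e^{-c\vre t/2})$ in $L^2$. The mean of $k_{g'}$ in that variable is $1$. Therefore
\[
\limsup_{t\to\infty}\|k_{g_t}-1\|_1\le\vre_1+\frac{2\eta\dim\fg}{c\vre}.
\]
The constants $c$ and $\vre$ do not depend on $\vre_1$ or $\eta$. Letting both tend to zero proves the theorem.
\end{proof}

\section{Applications}

Theorem \ref{thm:intro} is the case of Theorem \ref{thm:exponent} in which $G$ is simple. For the corollaries we need two values of \eqref{eq:a}.

For $\SO(p,q)$ with $p\le q$, in the standard representation, $2\rho(Y)=\sum_{i=1}^p(p+q-2i)Y_i$ and $\chi(Y)=Y_1$. So $a=p(q-1)$. For $\SL(n,\R)$ the maximum is attained at $Y=\operatorname{diag}(1,\dots,1,1-n)$, and $a=n^2-n$.

\begin{proof}[Proof of Corollary \ref{cor:forms}]
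Take $G=\SL(n,\R)$ and $H=\SO(p,q)$. Then $a=p(q-1)$ and $d=(n-1)(n+2)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quadrics}]
The stabilizer has Lie algebra $\mathfrak{so}(p,q)$, so $a=pq-\min(p,q)$ and $d=p+q$. The algebra $\mathfrak{so}(p+1,q)$ is simple unless the signature is $(2,2)$. In that case $\mathfrak{so}(1,2)$ is embedded diagonally, so F still holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:det}]
Take $G=L\times L$, realized by block diagonal matrices, and let $H$ be the diagonal subgroup. Conditions R and F hold. The variety $V$ is $L$, with the action $x\mapsto g_1^{-1}xg_2$. For $L=\SL(n,\R)$ we have $a/d=(n^2-n)/(n^2-1)$, which gives (i). For (ii) take $\Gamma=\Lambda\times\Lambda'$, and note that $\|\gamma_2\|\asymp\|\gamma_1\|$ when $x$ and $\gamma_1^{-1}x\gamma_2$ lie in a fixed compact set.
\end{proof}

\section{Examples}\label{sec:examples}

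We end with two examples that show the role of the hypotheses.

\subsection{Condition F}
Let $(G_1,H_1)=(\SL(3,\R),\SO(1,2))$ and $(G_2,H_2)=(\SO(3,1)^\circ,\SO(2,1)^\circ)$. Take $G=G_1\times G_2$ with the maximum norm, $H=H_1\times H_2$, and a product lattice. Condition R holds and almost every orbit is dense, but F fails. The two factors have exponents $1/5$ and $1/3$, so the product has exponent $1/5$. The pigeonhole value is $(1+1)/(5+3)=1/4$. Thus F cannot simply be dropped.

We do not know whether F can be dropped for irreducible lattices. If $H$ is a factor of $G$, then $\fq'=0$ and the deformation is not available.

\subsection{Exceptional dense orbits}
The asymptotics of \cite{GW} hold for every dense orbit, but Theorem \ref{thm:exponent} does not. In the setting of Corollary \ref{cor:forms}, take $\Gamma=\SL(n,\Z)$ and fix a form $y$ that is not proportional to a rational form. For each $k\ge1$, the set
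\[
\{x\in V:\ \dist(x\Gamma_T,y)>T^{-1/k}\text{ for some }T>k\}
\]
is open. It contains the forms proportional to rational ones, since their orbits are closed and miss $y$. So it is also dense. The points with dense orbit form a dense $G_\delta$ set. By Baire's theorem, there are dense orbits with $\dist(x\Gamma_T,y)\ge T^{-o(1)}$ along a sequence $T\to\infty$.

\end{document}
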